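\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\D}{\mathsf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ran}{\operatorname{Ran}}

\begin{document}

\title[Stability of solitons in $L^2$]{Asymptotic stability of solitons in $L^2$ for the nonlinear Schr\"odinger equation}
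\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that ground states of the three-dimensional nonlinear Schr\"odinger equation with a smooth focusing nonlinearity of mass-subcritical growth are orbitally and asymptotically stable in $L^2$. The perturbation need not be localized or symmetric, and its energy may be infinite. Any number of internal modes is allowed, under spectral and Fermi golden rule hypotheses of the kind used in the energy space. The result holds for sums of solitons which either stay far apart or collide at high speed, with constants independent of their number. We deduce that resolution into such solitons persists under $L^2$-small changes of the data, and that sparse infinite soliton trains are stable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns perturbations of solitons about which one knows only that their mass is small. For a nonlinear Schr\"odinger equation of mass-subcritical growth such data generate global solutions, and it is natural to ask whether the soliton survives. We show that it does, for smooth nonlinearities in three dimensions and under the spectral hypotheses customary in the theory of asymptotic stability. The solution stays close to the soliton in $L^2$ for all time, and converges to a nearby soliton plus a free wave. The same holds for any number of weakly interacting solitons.

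Orbital stability in $H^1$ is a consequence of the conservation of energy \cite{CL,W1,W2}. Stability below $H^1$, where this law is unavailable, was taken up by Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT1,CKSTT2}, who obtained, for power nonlinearities, bounds on time intervals polynomially long in the inverse size of the perturbation. Stability in $L^2$ for all time is known for the cubic equation on the line, by methods that use its integrability \cite{MP,CP,KoT}. We know of no such result for a non-integrable, translation invariant Schr\"odinger equation. The closest one is Beceanu's construction of a center-stable manifold in $\dot H^{1/2}$ for the unstable ground state of the cubic equation in three dimensions, which has no internal modes \cite{Be2}. That Strichartz estimates might remove smoothness assumptions from the stability theory was suggested in \cite{DSY}.

Internal modes are damped by their resonance with radiation \cite{Si,BP,SW}. With arbitrary internal modes, asymptotic stability of a moving soliton was proved by Cuccagna \cite{Cu} and Bambusi \cite{Ba}; see also \cite{CM}. In these papers the perturbation is small in $H^1$. Sums of solitons were treated in \cite{P,RSS}, for localized perturbations and without internal modes, and their orbital stability in $H^1$ was studied in \cite{MMT}. In \cite{AFS} the collision of two fast solitons is controlled in $L^2$ up to times logarithmic in the relative speed.

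\subsection{Description of the problem}

We study
\begin{equation}\label{eq:NLS}
i\partial_t\psi=-\Delta\psi-f(\psi),\qquad f(\psi)=g(|\psi|^2)\psi,\qquad x\in\bbR^3 .
\end{equation}
From now on we identify $\mathbb C$ with $\bbR^2$ and write $J$ for multiplication by the imaginary unit. The letter $i$ is reserved for the complexification of real spaces. The free evolution is $U(t)=e^{tJ\Delta}$.

\begin{itemize}
\item[(A1)] {\it Nonlinearity.} $g\in C^\infty([0,\infty))$, $g(0)=0$, $g'\ge0$, and for some $p\in[2,7/3)$ we have $|f''(\psi)|\le C|\psi|^{p-2}$ when $|\psi|\ge1$.
\end{itemize}
Then \eqref{eq:NLS} is globally well-posed in $L^2$, with solutions in $C(\bbR;L^2)\cap L^{10/3}_{\rm loc}(\bbR;L^{10/3})$; see \cite[Chapter 4]{Ca}. The remaining assumptions concern a frequency $\mu^0>0$.

\begin{itemize}
\item[(A2)] {\it Ground states.} For $\mu$ near $\mu^0$ there is a smooth family of positive radial Schwartz solutions $Q_\mu$ of $-\Delta Q_\mu+\mu Q_\mu=f(Q_\mu)$, with $\partial_\mu\|Q_\mu\|_2^2>0$. Put $Q=Q_{\mu^0}$. The operator $H=-\Delta+\mu^0-f'(Q)$ has exactly one negative eigenvalue, and its kernel is spanned by $JQ$ and the components of $\nabla Q$.
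\end{itemize}
Let $\cL=-JH$. It is classical \cite{W1,W2} that the generalized kernel of $\cL$ is spanned by $JQ$, $\nabla Q$, $JxQ$, $\partial_\mu Q$, and that the quadratic form of $H$ is positive on its skew-orthogonal complement. Hence the nonzero eigenvalues of $\cL$ are imaginary and semisimple. The essential spectrum is $\pm i[\mu^0,\infty)$.

\begin{itemize}
\item[(A3)] {\it Continuous spectrum.} $\cL$ has no eigenvalues in $\pm i[\mu^0,\infty)$, and $\pm i\mu^0$ are not resonances.
\end{itemize}
There are then finitely many nonzero eigenvalues $\pm i\lambda_l$, $0<\lambda_1<\dots<\lambda_n<\mu^0$, of finite multiplicity; $n=0$ is allowed. Let $P_d$ be the Riesz projection onto the discrete spectrum and $P_c=1-P_d$. By \cite[Theorems 1 and 2]{ES},
\begin{equation}\label{eq:disp}
\|e^{t\cL}P_c\|_{L^2\to L^2}\le C,\qquad \|e^{t\cL}P_c\|_{L^1\to L^\infty}\le C|t|^{-3/2}.
\end{equation}

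\begin{itemize}
\item[(A4)] {\it Non-resonance.} $m\cdot\lambda\ne\mu^0$ for $m\in\bbN^n$, and $k\cdot\lambda\neq0$ for all $k\in\mathbb Z^n\setminus\{0\}$ with $\sum_l|k_l|\lambda_l<4\mu^0$.
\end{itemize}

The real space $\cZ$ of internal modes consists of the sums $z=\sum_l z_l$, where $z_l=z_l^++z_l^-$, $z_l^+\in\ker(\cL-i\lambda_l)$ and $z_l^-=\overline{z_l^+}$. We give it the norm $|z|^2=\la Hz,z\ra$, which $e^{t\cL}$ preserves. Let $\cR$ be the finite set of minimal elements, for the componentwise order, of $\{m\in\bbN^n: m\cdot\lambda>\mu^0\}$, and put
\[
Z(z)=\sum_{m\in\cR}\prod_l|z_l|^{m_l}.
\]
The harmonics $\Phi_m(z)$ and their sources $G_m(z)$ are defined recursively. Put $\Phi_{e_l}=z_l^+$. If $|m|\ge2$, and either $m\cdot\lambda<\mu^0$ or $m\in\cR$, let $G_m$ be the coefficient of $s^m$ in
\[
\sum_{r\ge2}\frac1{r!}\,Jf^{(r)}(Q)\big(\Phi(s),\dots,\Phi(s)\big),\qquad \Phi(s)=\sum_{0<m'<m}s^{m'}\Phi_{m'} .
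\]
If $m\cdot\lambda<\mu^0$, put $\Phi_m=(i\,m\cdot\lambda-\cL)^{-1}G_m$. For a Schwartz function $u$ and $\kappa\in\bbR$ let
\[
\Gamma(u,\kappa)=\int_\bbR e^{-i\kappa\tau}\la e^{\tau\cL}P_cu,HP_cu\ra\,d\tau .
\]
The integral converges by \eqref{eq:disp}. It is nonnegative, being the Fourier transform of a positive definite function.

\begin{itemize}
\item[(A5)] {\it Fermi golden rule.} There is $c>0$ with $\sum_{m\in\cR}\Gamma(G_m(z),m\cdot\lambda)\ge c\,Z(z)^2$ for $|z|\le1$.
\end{itemize}
We call $\mu^0$ {\it admissible} if (A2)--(A5) hold. Without internal modes, (A4) and (A5) are void.

We turn to the initial condition. For $a,v\in\bbR^3$ and $\gamma\in\bbR$ let
\[
T_{a,v,\gamma}u(x)=e^{J(\gamma+\frac12v\cdot(x-a))}u(x-a).
\]
Fix a finite set $\cA$ of admissible frequencies and a number $\nu\in(0,1]$. We take
\begin{equation}\label{eq:data}
\psi(0)=\sum_{j=1}^NT_{a_j^0,v_j^0,\gamma_j^0}Q_{\mu_j^0}+w,\qquad N\ge1,\quad \mu_j^0\in\cA,\quad w\in L^2 .
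\end{equation}
The interaction of the solitons is measured by
\begin{gather*}
d_{jk}=\inf_{t\ge0}\big(|a_j^0-a_k^0+t(v_j^0-v_k^0)|-\nu t\big),\qquad
\ell_{jk}=\max\big(1,\,d_{jk},\,|v_j^0-v_k^0|\big),\\
\cJ=\sum_{j\ne k}\ell_{jk}^{-1/16}.
\end{gather*}
Thus a pair contributes little if it stays far apart, or if it has high relative speed. In the second case it may collide. The small parameter is
\[
\ep=\min\Big\{\|w\|_2,\ \sqrt N\,\|U(t)w\|_{L^2_tL^6_x\cap L^{10/3}_{t,x}(t\ge0)}\Big\}+\cJ^{1/2}.
\]

\subsection{Main result}

\begin{theorem}\label{th:main}
Assume {\rm (A1)}. There are $\ep_0,C>0$, depending only on $f$, $\cA$ and $\nu$, such that if $\ep\le\ep_0$, the solution of \eqref{eq:NLS}, \eqref{eq:data} has the form
\[
\psi(t)=\sum_{j=1}^NT_{a_j(t),v_j(t),\gamma_j(t)}Q_{\mu_j(t)}+U(t)w+r(t),\qquad t\ge0,
\]
where the parameters are continuous and
\begin{equation}\label{eq:orb}
\sup_{t\ge0}\|r(t)\|_2^2+\sum_j\sup_{t\ge0}\big(|\mu_j(t)-\mu_j^0|^2+|v_j(t)-v_j^0|^2\big)\le C\ep^2 .
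\end{equation}
As $t\to\infty$, the parameters $\mu_j(t)$ and $v_j(t)$ have limits $\mu_j^+$ and $v_j^+$. There is $w_+\in L^2$ with $\|w_+-w\|_2\le C\ep$ such that
\begin{equation}\label{eq:res}
\Big\|\psi(t)-\sum_{j=1}^NT_{a_j(t),v_j^+,\gamma_j(t)}Q_{\mu_j^+}-U(t)w_+\Big\|_2\to0,\qquad \frac{a_j(t)}t\to v_j^+ .
\end{equation}
\end{theorem}

In particular, if $\mu^0$ is admissible and $\|\psi(0)-Q\|_2\le\ep_0$, then
\[
\sup_{t\ge0}\ \inf_{a,\gamma}\|\psi(t)-e^{J\gamma}Q(\cdot-a)\|_2\le C\|\psi(0)-Q\|_2 .
\]
The theorem also allows $w$ to have large mass, if it is already dispersed. This gives a statement about large solutions.

\begin{corollary}\label{cor:open}
Suppose that an $L^2$ solution $\psi$ satisfies \eqref{eq:res} with $N\ge1$, admissible frequencies $\mu_j^+$, distinct velocities $v_j^+$ and any $w_+\in L^2$. Given $\beta>0$, every solution with data close enough to $\psi(0)$ in $L^2$ satisfies \eqref{eq:res} with the same $N$, and with asymptotic data within distance $\beta$ of $(\mu_j^+,v_j^+,w_+)$.
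\end{corollary}

Since the constants do not depend on $N$, we can also take infinitely many solitons.

\begin{corollary}\label{cor:train}
Let $N=\infty$ in \eqref{eq:data}, and suppose that
\[
\ep':=\|w\|_2+\Big(\sum_{j\ne k}\max(1,d_{jk})^{-1/16}\Big)^{1/2}\le\ep_0 .
\]
Let $\psi_{\rm sol}(t)$ be the sum of the exact one-soliton solutions with these initial parameters. There is a unique solution with $\psi-\psi_{\rm sol}\in C([0,\infty);L^2)\cap L^{10/3}_{\rm loc}([0,\infty);L^{10/3})$. For every $t\ge0$ there are parameters such that
\[
\Big\|\psi(t)-\sum_jT_{a_j,v_j,\gamma_j}Q_{\mu_j}\Big\|_2^2+\sum_j\big(|\mu_j-\mu_j^0|^2+|v_j-v_j^0|^2\big)\le C\ep'^2 .
\]
\end{corollary}

The proof has three steps. First, each soliton is replaced by an excited profile that carries its internal modes, following the refined profile method of Cuccagna and Maeda \cite{CM}. We split the solution into these profiles and a skew-orthogonal remainder. As in \cite{AFS}, the splitting stays nondegenerate during a fast collision because of the oscillating relative phase. Second, we view the remainder as a free wave driven by sources carried by the solitons, and compute it near each soliton up to a small error in $L^2_t$. The drift of the parameters is handled by an argument of Beceanu \cite{Be}. The exchange of waves between two solitons is small because such a wave is either fast relative to one of them, or has traveled long enough to disperse. No derivative of the remainder is used. Third, the energy of the {\it profile}, which is finite, replaces the energy of the solution. By (A5) it decreases up to small errors, and this yields orbital stability and decay at the same time.

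\begin{remark}
Examples for (A1) are the saturable nonlinearity $g(s)=s/(1+s)$ and the regularized powers $g(s)=(1+s)^{(q-1)/2}-1$, $1<q<7/3$. The sign of $g'$ is used only to quote \eqref{eq:disp}. As in \cite{Cu,Ba,CM}, admissibility is a hypothesis; we do not verify it for a particular $g$. Pure subcritical powers are not covered. They have solitons of arbitrarily small mass, and we do not decide the orbital stability of their ground states in $L^2$.
\end{remark}

Sections \ref{sec:ham} and \ref{sec:man} describe the symmetries and the excited profiles. The decomposition is set up in Section \ref{sec:dec}, and the equations for its parameters are derived in Section \ref{sec:mod}. Sections \ref{sec:rad} and \ref{sec:damp} estimate the radiation and the internal modes. Theorem \ref{th:main} is proved in Section \ref{sec:proof} and the corollaries in Section \ref{sec:com}. The profiles are constructed in the Appendix.

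\subsection{Notation}
\begin{itemize}
\item $\la\cdot,\cdot\ra$ is the inner product of $L^2(\bbR^3;\bbR^2)$, extended to the complexification so as to be antilinear in the second argument. $\cS$ is the Schwartz space, and $\bbN$ contains $0$.
\item $\la x\ra=(1+|x|^2)^{1/2}$ and $\|u\|_\pm=\|\la x\ra^{\pm2}u\|_2$. For a family $u=(u_j)$ of functions of $(t,x)$, $\|u\|_{Y_\pm}^2=\sum_j\int\|u_j(t)\|_\pm^2\,dt$. For $\cS$-valued functions, $O(\cdot)$ refers to every seminorm.
\item A polynomial on $\cZ$ which is homogeneous of degree $\alpha_l$ in $z_l^+$ and $\beta_l$ in $z_l^-$, for each $l$, has {\it multidegree} $\alpha+\beta$ and {\it weight} $\alpha-\beta$. If it has weight $k$, the substitution $z\mapsto e^{\tau\cL}z$ multiplies it by $e^{i\tau k\cdot\lambda}$.
\item Implicit constants depend only on $f$, $\cA$, $\nu$.
\end{itemize}

\section{Hamiltonian structure and symmetries}\label{sec:ham}

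The symplectic form is $\Omega(u,v)=\la Ju,v\ra$. A functional $\Phi$ has the vector field $X_\Phi=-J\Phi'$, so that $d\Phi=\Omega(X_\Phi,\cdot)$. The energy $E$, the mass $M=\frac12\|\psi\|_2^2$ and the momentum $P=-\frac12\la J\nabla\psi,\psi\ra$ have the fields
\[
X(\psi):=X_E(\psi)=J(\Delta\psi+f(\psi)),\qquad X_M(\psi)=-J\psi,\qquad X_P(\psi)=-\nabla\psi .
\]
Equation \eqref{eq:NLS} reads $\partial_t\psi=X(\psi)$. For $\Phi=E,M,P$ we have $\Omega(X_\Phi,X)=0$ on $\cS$.

The operators $T_{a,v,\gamma}$ form a group, preserve $\Omega$ and commute with $f$. If the parameters of $T=T_{a,v,\gamma}$ depend on time, differentiation gives
\begin{equation}\label{eq:frame}
(\partial_t-J\Delta)Tu=T(\partial_t-J\Delta+\fa)u,\qquad \fa=J\theta-b\cdot\nabla+Jc\cdot x,
\end{equation}
where
\begin{equation}\label{eq:tbc}
\theta=\dot\gamma-\tfrac12v\cdot\dot a+\tfrac14|v|^2,\qquad b=\dot a-v,\qquad c=\tfrac12\dot v .
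\end{equation}
The Galilean transformations $T_{tv',v',t|v'|^2/4}$ commute with $\partial_t-J\Delta$. Multiplying $T$ on the left by one of them adds $v'$ to $v$ and leaves $\theta,b,c$ unchanged. In any single estimate we may therefore assume that a chosen velocity is zero.

\section{The manifold of excited solitons}\label{sec:man}

Fix an admissible $\mu^0$, and let $\zeta=(\mu,z)$ range over a small neighborhood of $\zeta^0=(\mu^0,0)$ in $\bbR\times\cZ$. For $\xi=(\theta,b,c,\zeta')\in\bbR^7\times(\bbR\times\cZ)$ let $\fa(\xi)$ be the operator in \eqref{eq:frame}. For a smooth $\cS$-valued function $\Phi(\zeta)$ put
\[
\D\Phi\,\xi=\fa(\xi)\Phi+\partial_\zeta\Phi\,\zeta' .
\]
The following lemma is proved in the Appendix. In it, $z^\alpha$ denotes a monomial in real coordinates adapted to the splitting $z=\sum z_l$.

\begin{lemma}\label{lm:profile}
There are smooth functions $\Psi(\zeta),R(\zeta)\in\cS$ and $\xi_*(\zeta)$ with $\Psi(\mu,0)=Q_\mu$, $\partial_z\Psi(\zeta^0)z=z$, $\xi_*(\mu,0)=(\mu,0,0,0)$, and
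\begin{equation}\label{eq:profile}
X(\Psi)=\D\Psi\,\xi_*+R,\qquad \Omega(R,\D\Psi\,\xi)=0\quad\text{for all }\xi .
\end{equation}
They have the following properties.
\begin{itemize}
\item[(i)] $R=\sum_\alpha z^\alpha r_\alpha(\zeta)$, where $z^\alpha$ runs over the monomials with multidegree in $\cR$ and $r_\alpha$ is smooth with values in $\cS$. The polynomial $R^0(z)=\sum_\alpha z^\alpha r_\alpha(\zeta^0)$ takes values in $\Ran P_c$. For $m\in\cR$, its part of weight $m$ is $P_cG_m(z)$.
\item[(ii)] The $z_l$-component of $\xi_*$ is $\cL z_l+O(|\zeta-\zeta^0||z_l|+Z(z))$.
\end{itemize}
\end{lemma}

At $\zeta^0$ the map $\D\Psi$ is an isomorphism onto $\Ran P_d$, on which $\Omega$ is nondegenerate. Hence the form $\Omega(\D\Psi\,\xi,\D\Psi\,\xi')$ is uniformly nondegenerate near $\zeta^0$. Also $|m|\ge2$ for $m\in\cR$, so $Z=O(|z|^2)$ and $\D R\,\xi=O(|z||\xi|)$.

\begin{lemma}\label{lm:tangent}
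Let $\zeta_*'$ be the last component of $\xi_*$. For every fixed $\xi$,
\[
\big(X'(\Psi)-\fa(\xi_*)\big)\D\Psi\,\xi-\partial_\zeta(\D\Psi\,\xi)\,\zeta_*'-\D R\,\xi\in\Ran\D\Psi .
\]
\end{lemma}

\begin{proof}
Apply $\fa(\xi)+\zeta'\cdot\partial_\zeta$ to the first equation in \eqref{eq:profile}. Since $\fa(\xi)f(\Psi)=f'(\Psi)\fa(\xi)\Psi$ and $[J\Delta,\fa(\xi)]=-2c\cdot\nabla$, the left side becomes $X'(\Psi)\D\Psi\,\xi+2c\cdot\nabla\Psi$. The right side becomes
\[
\fa(\xi_*)\D\Psi\,\xi+\partial_\zeta(\D\Psi\,\xi)\zeta_*'+\D R\,\xi+[\fa(\xi),\fa(\xi_*)]\Psi+\D\Psi\,(\partial_\zeta\xi_*\,\zeta').
\]
The commutator is a real multiple of $J$, and the claim follows.
\end{proof}

\section{Skew-orthogonal decomposition}\label{sec:dec}

We use Lemma \ref{lm:profile} at each frequency $\mu_j^0$, and omit the index $j$ on $\Psi,\cL,R^0$, etc.\ when it is clear. We look for a decomposition
\begin{equation}\label{eq:dec}
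\psi=\sum_jT_j\Psi_j+\eta,\qquad \Omega(\eta_j,\D\Psi_j\,\xi)=0\quad\text{for all }j,\xi,
\end{equation}
where $T_j=T_{a_j,v_j,\gamma_j}$, $\Psi_j=\Psi(\zeta_j)$, $\zeta_j=(\mu_j,z_j)$ and $\eta_j=T_j^{-1}\eta$. From here on $z_j$ denotes the internal state of the $j$-th soliton, with components $z_{j,l}$.

Decay, and two integrations by parts in the relative phase (cf.\ \cite[Section 4]{AFS}), give
\begin{equation}\label{eq:gram}
|\la T_j\phi,T_k\phi'\ra|\lesssim\la a_j-a_k\ra^{-2}\la v_j-v_k\ra^{-2}\|\phi\|_*\|\phi'\|_*
\end{equation}
for a fixed Schwartz norm $\|\cdot\|_*$. We also have, for $t\ge0$ and any $T=T_{a,v,\gamma}$,
\begin{equation}\label{eq:pair}
|\la U(t)w,T\phi\ra|\lesssim\min\big\{\|w\|_2,\|Uw\|_{L^2_tL^6_x}\big\}\|\phi\|_* .
\end{equation}
For the second bound, write the pairing as $\int_0^1\la U(t+s)w,U(s)T\phi\ra\,ds$ and use $\|U(s)T\phi\|_{6/5}=\|U(s)\phi\|_{6/5}$.

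\begin{proposition}\label{pr:dec}
If $\ep$ is small, $\psi(0)$ has a decomposition \eqref{eq:dec} with $T_j=T_{a_j^0,v_j^0,\gamma_j^0}T_{\sigma_j}$, $\sigma_j\in\bbR^7$, and
\[
\sum_j\big(|\sigma_j|^2+|\zeta_j-\zeta_j^0|^2\big)+\|\eta(0)-w\|_2^2\lesssim\ep^2 .
\]
\end{proposition}

\begin{proof}
Regard the left sides of the orthogonality conditions as a function $\mathcal F$ of $y=(\sigma_j,\zeta_j-\zeta_j^0)_j$, and use Euclidean norms. For small $y$ and $j\ne k$, the factor in \eqref{eq:gram} is $O(\ell_{jk}^{-2})$. By Schur's test,
\begin{equation}\label{eq:bessel}
\Big\|\sum_jT_j\phi_j\Big\|_2^2\lesssim\sum_j\|\phi_j\|_*^2 .
\end{equation}
The dual of this bound, together with \eqref{eq:pair}, gives $|\mathcal F(0)|\lesssim\ep$.

The derivative $\mathcal F'(y)$ is the sum of a matrix of pairings between tangent vectors of the profiles and a block diagonal matrix of pairings between $\eta_j$ and Schwartz functions. By \eqref{eq:gram} and \eqref{eq:pair}, it is within $O(|y|+\ep)$, in operator norm, of a constant block diagonal matrix with uniformly invertible blocks. The contraction principle gives a zero of $\mathcal F$ with $|y|\lesssim\ep$. The bound on $\eta(0)-w$ follows from \eqref{eq:bessel}.
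\end{proof}

Suppose that this decomposition extends to $[0,t_*]$ with absolutely continuous parameters. Let $\xi_j=(\theta_j,b_j,c_j,\dot\zeta_j)$ be given by \eqref{eq:tbc}, and put
\[
\rho_j=\xi_j-\xi_*(\zeta_j),\qquad Z_j=Z(z_j).
\]
With all norms taken over $[0,t_*]$, define $A=A_1+A_2+\|\rho\|_{L^2_t\ell^2+L^1_t\ell^1}$, where
\begin{align*}
A_1&=\|\eta\|_{L^{10/3}_{t,x}}+\|(\eta_j)\|_{Y_-}+\|\eta-Uw\|_{L^\infty_tL^2_x},\\
A_2^2&=\sum_j\Big(\|Z_j\|_{L^2_t}^2+\sup_t|\zeta_j-\zeta_j^0|^2+\sup_t|v_j-v_j^0|^2\Big).
\end{align*}
Until the end of Section \ref{sec:damp} we assume
\begin{equation}\label{eq:boot}
A\le\delta,\qquad \ep\le\delta,
\end{equation}
with $\delta$ small. We write $o(1)$ for quantities that tend to zero with $\delta$, uniformly in $N$, $t_*$ and the data. Note that $\cJ\le\ep^2$.

From \eqref{eq:boot} we get, for $s\le t$,
\begin{equation}\label{eq:path}
\int_s^t|\xi_j-(\mu_j^0,0,0,0)|\,dt'+|a_j(t)-a_j(s)-(t-s)v_j^0|\lesssim\delta(1+t-s).
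\end{equation}
Introduce the weights
\[
\omega_j=\la x-a_j(t)\ra^{-4},\qquad W=\sum_j\omega_j,\qquad I=\sum_{j\ne k}\omega_j\omega_k .
\]
Then $\|(\eta_j)\|_{Y_-}^2=\iint W|\eta|^2$.

\begin{lemma}\label{lm:sep}
For $j\ne k$,
\[
\la a_j-a_k\ra\la v_j-v_k\ra\gtrsim\ell_{jk},\qquad \int\la a_j-a_k\ra^{-2}dt\lesssim\ell_{jk}^{-1}.
\]
Consequently \eqref{eq:bessel} holds on $[0,t_*]$, and $\|I\|_{L^q_{t,x}}\lesssim\cJ$ for $1\le q\le2$.
\end{lemma}

\begin{proof}
Put $y=a_j-a_k$. The number $\ell_{jk}$ is large, since $\cJ$ is small. If $\ell_{jk}=d_{jk}$, then \eqref{eq:path} gives $|y(t)|\ge\ell_{jk}-1+\nu t/2$. Otherwise $|v_j-v_k|\ge\ell_{jk}-1$ and $|y(t)-y(s)|\ge(\ell_{jk}-1)|t-s|-1$, so $\{t:|y(t)|\le r\}$ has measure $O((1+r)/\ell_{jk})$. The displayed bounds follow in both cases. Finally, $\int\omega_j\omega_k\,dx\lesssim\la y\ra^{-4}$ and $\omega_j\omega_k\le1$, so $\|\omega_j\omega_k\|_{L^q_{t,x}}\lesssim\ell_{jk}^{-1/q}$.
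\end{proof}

\section{Equations of motion for the parameters}\label{sec:mod}

Write $R_j=R(\zeta_j)$. By \eqref{eq:frame} and \eqref{eq:profile},
\begin{equation}\label{eq:TPsi}
\partial_t(T_j\Psi_j)=X(T_j\Psi_j)+T_j(\D\Psi_j\,\rho_j-R_j).
\end{equation}
Subtracting these equations from \eqref{eq:NLS} gives
\begin{equation}\label{eq:eta}
(\partial_t-J\Delta)\eta=\sum_kT_k\big(Jf'(\Psi_k)\eta_k+R_k-\D\Psi_k\,\rho_k\big)+J\cE,
\end{equation}
where $\cE=f(\psi)-\sum_kf(T_k\Psi_k)-\sum_kf'(T_k\Psi_k)\eta$.

\begin{lemma}\label{lm:err}
$\|\cE\|_{L^{10/7}_{t,x}}+\|W\cE\|_{L^1_{t,x}}\lesssim A^2+\cJ$.
\end{lemma}

\begin{proof}
By (A1), $|f''(u)|\lesssim\min(|u|,|u|^{1/3})$. Also $|T_k\Psi_k|\lesssim\omega_k$. If $h$ is smooth with $h(0)=0$, then $|h(\sum u_k)-\sum h(u_k)|\lesssim\sum_{j\ne k}|u_j||u_k|$ as long as $\sum|u_k|\lesssim1$. Apply this to $f$ and $f'$, and expand in $\eta$. On the set $\{W\le2\}$, where $I\le2W$, we obtain
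\[
|\cE|\lesssim I+W|\eta|^2+|\eta|^{7/3}.
\]
On this set $W|\eta|^2$ has norm $O(A^2)$ in $L^1$ and in $L^{5/3}$, hence in $L^{10/7}$. Moreover $W|\eta|^{7/3}\lesssim W|\eta|^2+|\eta|^{10/3}$.

On $\{W>2\}$ we have $I\ge W^2-W\ge W^2/2$ and $|\cE|\lesssim W^{7/3}+|\eta|^{7/3}$. There, $|\cE|\lesssim I^{7/6}+|\eta|^{7/3}$ and $W|\cE|\lesssim I^{5/3}+|\eta|^{10/3}$. Lemma \ref{lm:sep} completes the proof.
\end{proof}

\begin{proposition}\label{pr:mod}
We have $\rho=\rho'+\rho''$ with
\begin{equation}\label{eq:rho}
\|\rho'\|_{L^2_t\ell^2}\lesssim\delta A,\qquad \|\rho''\|_{L^1_t\ell^1}\lesssim A^2+\cJ .
\end{equation}
There are linear forms $\fe_j(t)$ with $\sum_j\|\fe_j\|_{L^1_t}\lesssim A^2+\cJ$ such that, for almost every $t$ and all $\xi$,
\begin{equation}\label{eq:mod}
\Omega(\D\Psi_j\,\rho_j,\D\Psi_j\,\xi)=-\Omega(\eta_j,\D R_j\,\xi)+\fe_j(\xi).
\end{equation}
\end{proposition}

\begin{proof}
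By \eqref{eq:frame} and \eqref{eq:eta},
\[
\partial_t\eta_j=\big(X'(\Psi_j)-\fa(\xi_j)\big)\eta_j+R_j-\D\Psi_j\,\rho_j+\dots,
\]
where the dots stand for $T_j^{-1}$ applied to $J\cE$ and to the terms with $k\ne j$. Differentiate the orthogonality condition in \eqref{eq:dec}. The operator $X'(\Psi_j)-\fa(\xi_j)$ is antisymmetric for $\Omega$, so it can be moved onto the Schwartz function $\D\Psi_j\,\xi$. The term $R_j$ drops out by \eqref{eq:profile}. Write $\xi_j=\xi_*+\rho_j$ and use Lemma \ref{lm:tangent}. This gives \eqref{eq:mod}, with
\begin{equation}\label{eq:e}
|\fe_j|\lesssim|\rho_j|\min(\delta,\|\eta_j\|_-)+\sum_{k\ne j}\frac{|\rho_k|}{\la a_j-a_k\ra^{2}\la v_j-v_k\ra^{2}}+h_j,
\end{equation}
where
\[
h_j=\int\omega_j\Big(|\cE|+\sum_{k\ne j}\omega_k(1+|\eta|)\Big)dx .
\]
In the first term of \eqref{eq:e} we used that pairings of $\eta_j$ with Schwartz functions are $O(\delta)$, by \eqref{eq:pair} and \eqref{eq:boot}. Lemmas \ref{lm:sep} and \ref{lm:err} give $\|h\|_{L^1_t\ell^1}\lesssim A^2+\cJ$.

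The form on the left of \eqref{eq:mod} is nondegenerate, so
\[
|\rho_j|\lesssim\delta\|\eta_j\|_-+h_j+\sum_{k\ne j}\ell_{jk}^{-2}|\rho_k| .
\]
The nonnegative matrix $(\ell_{jk}^{-2})_{j\ne k}$ has norm at most $\cJ$ on $\ell^1$ and on $\ell^2$. A Neumann series gives \eqref{eq:rho}. We insert \eqref{eq:rho} in \eqref{eq:e} and use $\|\la a_j-a_k\ra^{-2}\|_{L^2_t}\lesssim\ell_{jk}^{-1/2}$. This proves the bound on $\fe_j$.
\end{proof}

We record a consequence. By Lemma \ref{lm:profile}(ii),
\begin{equation}\label{eq:zdot}
\dot z_{j,l}=\cL z_{j,l}+O(\delta|z_{j,l}|+Z_j+|\rho_j|).
\end{equation}
If $\pi$ is a polynomial whose multidegrees lie in $\cR$, then $|z_l||\partial_{z_l}\pi|\lesssim Z$ and $|\partial_z\pi|\lesssim|z|$. Hence
\begin{equation}\label{eq:poly}
\frac d{dt}\pi(z_j)=\partial_z\pi(z_j)\,\cL z_j+O(\delta Z_j+\delta|\rho_j|).
\end{equation}

\section{Control of the radiation}\label{sec:rad}

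A source $F$ carried by the $k$-th soliton produces, in the frame of the $j$-th, the wave
\[
\cK_{jk}F(t)=\int_0^tT_j(t)^{-1}U(t-s)T_k(s)F(s)\,ds .
\]
We compare $\cK_{jj}$ with $\cK_j^0F(t)=\int_0^te^{(t-s)J(\Delta-\mu_j^0)}F(s)\,ds$. Norms of these operators are taken from $L^2_t(\|\cdot\|_+)$ to $L^2_t(\|\cdot\|_-)$. Their kernels have norm $O(\la t-s\ra^{-3/2})$ by the free dispersive estimate, so the operators are uniformly bounded.

\begin{lemma}\label{lm:lin}
{\rm (a)} $\|\cK_{jk}\|\lesssim\ell_{jk}^{-1/16}$ for $j\ne k$.

{\rm (b)} $\|\cK_{jj}-\cK_j^0\|=o(1)$.

{\rm (c)} If $(\partial_t-J\Delta)u=\sum_kT_kF_k+\widetilde F$, then
\[
\|u\|_{L^\infty_tL^2_x\cap L^{10/3}_{t,x}}+\|(T_j^{-1}u)\|_{Y_-}\lesssim\|u(0)\|_2+\|F\|_{Y_+}+\|\widetilde F\|_{L^{10/7}_{t,x}+L^1_tL^2_x}.
\]
\end{lemma}

\begin{proof}
(a) Assume $v_k^0=0$, and put $\ell=\ell_{jk}$, $L=\ell^{1/8}$, $\Lambda=\ell^{1/2}$. Phases do not affect the norm, so we must bound
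\[
F\mapsto\la x-a_j(t)\ra^{-2}\int_0^tU(t-s)\la x-a_k(s)\ra^{-2}F(s)\,ds
\]
on $L^2_{t,x}$. The region $t-s>L$ contributes $O(L^{-1/2})=O(\ell^{-1/16})$. For the region $t-s\le L$ we may assume that $F$ is supported in a time interval of length $L$, since the images of consecutive intervals overlap boundedly. On time intervals of length $2L$, \eqref{eq:path} gives fixed points $y,y'$ with
\[
\la x-a_k(s)\ra^{-2}\lesssim L\la x-y\ra^{-1},\qquad \la x-a_j(t)\ra^{-2}\lesssim L\la x-y'-tv_j^0\ra^{-1}.
\]
We use the local smoothing estimate \cite{BK}
\begin{equation}\label{eq:smooth}
\|\la x\ra^{-1}|\nabla|^{1/2}U(t)\phi\|_{L^2_{t,x}}\lesssim\|\phi\|_2 .
\end{equation}
Let $\chi$ be a smooth Fourier cutoff at scale $\Lambda$, equal to $1$ on frequencies of size at most $\Lambda$ and to $0$ beyond $2\Lambda$. Write $U=U(1-\chi)+U\chi$.

For $U(1-\chi)$, the dual of \eqref{eq:smooth} bounds the integral in $L^2_x$ by $CL\Lambda^{-1/2}\|F\|_{L^2_{t,x}}$ for each $t$. This part has norm $O(L^{3/2}\Lambda^{-1/2})=O(\ell^{-1/16})$.

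For $U\chi$, suppose first that $\ell=|v_j^0|$. The frequencies in the support of $\chi$ are at distance at least $\Lambda$ from $v_j^0/2$. Apply \eqref{eq:smooth} in the frame moving with velocity $v_j^0$, for each $s$, and integrate in $s$. This gives the same bound.

Suppose now that $\ell=d_{jk}$. Then $|a_j(t)-a_k(s)|\ge\ell/2$, so $\la x-a_j(t)\ra^{-2}\lesssim\ell^{-1}\la x-a_k(s)\ra$. From $xU(\tau)=U(\tau)(x-2\tau J\nabla)$ we get $\|\la x\ra U(\tau)\chi\la x\ra^{-1}\|\lesssim\Lambda L$ for $0\le\tau\le L$. This part has norm $O(\Lambda L^2/\ell)=O(\ell^{-1/4})$.

(b) We argue as in \cite{Be}. Fix $\tau=t-s>0$ and assume $v_j(s)=0$. By \eqref{eq:tbc} and \eqref{eq:path}, the quantities
\[
v_j(t),\qquad a_j(t)-a_j(s),\qquad \gamma_j(t)-\gamma_j(s)-\mu_j^0\tau
\]
are $O(\delta\la\tau\ra^3)$. The integral kernel of $U(\tau)$ is bounded and continuous, and $\la x\ra^{-2}\in L^2$. By dominated convergence,
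\[
\la x\ra^{-2}\big(T_j(t)^{-1}U(\tau)T_j(s)-e^{-J\mu_j^0\tau}U(\tau)\big)\la x\ra^{-2}
\]
tends to zero in Hilbert--Schmidt norm as $\delta\to0$, uniformly in $s$ and in the parameters. Its operator norm is also $O(\la\tau\ra^{-3/2})$. Dominated convergence in $\tau$ and Young's inequality give (b).

(c) By (a) and Schur's test, the matrix $(\cK_{jk})$ is bounded from $Y_+$ to $Y_-$. Let $\mathcal T\phi=(T_j(t)^{-1}U(t)\phi)_j$. Then $\mathcal T\mathcal T^*$ is the sum of this matrix and its adjoint, so $\mathcal T:L^2\to Y_-$ is bounded. We also have the Strichartz estimate $\|U\phi\|_{L^{10/3}_{t,x}}\lesssim\|\phi\|_2$. These bounds and their duals give all the terms involving $u(0)$, $L^1_tL^2_x$ or $L^\infty_tL^2_x$. The three remaining retarded estimates follow from the Christ--Kiselev lemma \cite{CK}, since $10/7<2<10/3$.
\end{proof}

The stationary response to the source $R^0$ is the polynomial
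\[
\Theta(z)=\int_0^\infty e^{\tau\cL}R^0(e^{-\tau\cL}z)\,d\tau .
\]
By \eqref{eq:disp}, $\|e^{\tau\cL}P_cu\|_-\lesssim\la\tau\ra^{-3/2}\|u\|_+$. Hence $\|\Theta(z)\|_-\lesssim Z(z)$.

\begin{proposition}\label{pr:rad}
We have
\[
\|(\eta_j-\Theta(z_j))\|_{Y_-}\lesssim\ep+o(1)A,\qquad A_1\lesssim\ep+A_2+o(1)A .
\]
\end{proposition}

\begin{proof}
Write the right side of \eqref{eq:eta} as $\sum_kT_kF_k+\widetilde F$, where
\[
F_k=Jf'(\Psi_k)\eta_k+R_k-\D\Psi_k\,\rho_k',\qquad \widetilde F=J\cE-\sum_kT_k\D\Psi_k\,\rho_k'' .
\]
By Lemma \ref{lm:err} and \eqref{eq:rho}, $\widetilde F$ has norm $O(A^2+\cJ)=O(\delta A+\ep)$ in $L^{10/7}_{t,x}+L^1_tL^2_x$.

Put $B=Jf'(Q)-(\cL+1)P_d$, so that $\|Bu\|_+\lesssim\|u\|_-$. The projection $P_d$ is skew-orthogonal, and $\D\Psi_j$ is within $O(\delta)$ of its value at $\zeta_j^0$. Therefore \eqref{eq:dec} gives $P_d\eta_j=O(\delta\|\eta_j\|_-)$, and
\begin{equation}\label{eq:F}
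\|(F_j-B\eta_j-R^0(z_j))\|_{Y_+}\lesssim\delta A .
\end{equation}
Next, $\|\eta(0)-w\|_2\lesssim\ep$ and $\|Uw\|_{L^{10/3}_{t,x}}+\|(T_j^{-1}Uw)\|_{Y_-}\lesssim\ep$. The latter follows from Lemma \ref{lm:lin}(c) or from H\"older's inequality, according to which term attains the minimum in the definition of $\ep$. Duhamel's formula and Lemma \ref{lm:lin} now give
\begin{equation}\label{eq:duh}
\eta_j=\cK_j^0\big(B\eta_j+R^0(z_j)\big)+u_j,\qquad \|u\|_{Y_-}\lesssim\ep+o(1)A .
\end{equation}

The operator $J(\Delta-\mu_j^0)+B=\cL P_c-P_d$ generates $e^{t\cL}P_c+e^{-t}P_d$. By \eqref{eq:disp}, its retarded Duhamel operator $\cG$ is bounded in the same norm as $\cK_j^0$. It satisfies $\cG=(1+\cG B)\cK_j^0$. Applying $1+\cG B$ to \eqref{eq:duh}, we find
\[
\eta_j=\cG R^0(z_j)+(1+\cG B)u_j .
\]

It remains to compare $\cG R^0(z_j)(t)=\int_0^te^{\tau\cL}R^0(z_j(t-\tau))\,d\tau$ with $\Theta(z_j(t))$. Let $L=\delta^{-2/3}$. For $t\le L$ both have norm $O(\delta\sup|z_j|)$, which contributes $O(L^{1/2}\delta A)$ in $Y_-$. In both integrals the range $\tau>L$ contributes $O(L^{-1/2}A)$. For $\tau\le L\le t$, differentiate $s\mapsto R^0(e^{(t-\tau-s)\cL}z_j(s))$ and use \eqref{eq:poly}. This gives
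\[
\big\|R^0(z_j(t-\tau))-R^0(e^{-\tau\cL}z_j(t))\big\|_+\lesssim\delta\int_{t-L}^t(Z_j+|\rho_j|)\,ds,
\]
which contributes $O(\delta LA)$. The total is $O(\delta^{1/3}A)$, and the first estimate follows.

By the first estimate and \eqref{eq:F}, $\|F\|_{Y_+}\lesssim\ep+A_2+o(1)A$. Lemma \ref{lm:lin}(c), applied to $\eta-Uw$, gives the second.
\end{proof}

\section{Damping of the internal modes}\label{sec:damp}

\begin{lemma}\label{lm:fgr}
Let $q(z)=\Omega\big(\Theta(z),\partial_zR^0(z)\cL z\big)$, and let $q_k$ be its part of weight $k$. Then $q_0(z)\le-cZ(z)^2$ for $|z|\le1$, with $c>0$.
\end{lemma}

\begin{proof}
Let $R^0_k$ and $\Theta_k$ be the parts of weight $k$, and put $\kappa=k\cdot\lambda$. Then $\Theta_k=\int_0^\infty e^{-i\kappa\tau}e^{\tau\cL}R^0_k\,d\tau$, so $(\cL-i\kappa)\Theta_k=-R^0_k$ in the sense of distributions. Since $J\cL=H$,
\[
q_0=\sum_k\la J\Theta_k,i\kappa R^0_k\ra=-\sum_k\la JR^0_k,R^0_k\ra-\sum_k\la\Theta_k,HR^0_k\ra .
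\]
The left side is real and the first sum on the right is imaginary. Hence $q_0=-\frac12\sum_k\Gamma(R^0_k,k\cdot\lambda)$. Every $\Gamma$ is nonnegative. We keep the terms with $k\in\cR$ and use Lemma \ref{lm:profile}(i) and (A5).
\end{proof}

\begin{proposition}\label{pr:damp}
$A_2^2\lesssim\ep^2+\ep A+o(1)A^2$.
\end{proposition}

\begin{proof}
Fix $j$, assume $v_j^0=0$, and let $S=E+\mu_j^0M$. We evaluate $M$, $P$ and $S$ on the Schwartz function $T_j\Psi_j$, and call the values $M_j,P_j,S_j$. At this point
\[
X_M=T_j\D\Psi_j\,\xi_M,\qquad X_{P}=T_j\D\Psi_j\,\xi_P,\qquad X_S=T_j(\D\Psi_j\,\xi_S+R_j).
\]
Here $\xi_M$ and $\xi_P$ are bounded and have no $\zeta'$-component, while
\[
\xi_S=\xi_*(\zeta_j)+(-\mu_j^0-\tfrac14|v_j|^2,\,v_j,\,0,\,0)=O(\delta).
\]
For $\Phi=M,P,S$, equations \eqref{eq:TPsi}, \eqref{eq:profile} and \eqref{eq:mod} give
\begin{equation}\label{eq:balance}
\dot\Phi_j=\Omega(\D\Psi_j\,\xi_\Phi,\D\Psi_j\,\rho_j)=\Omega(\eta_j,\D R_j\,\xi_\Phi)-\fe_j(\xi_\Phi).
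\end{equation}

For the mass and the momentum, $\D R_j\,\xi_\Phi=O(Z_j)$. Therefore
\begin{equation}\label{eq:MP}
\sum_j\int\big(|\dot M_j|+|\dot P_j|\big)dt\lesssim A^2+\cJ .
\end{equation}
Since $\cZ$ is skew-orthogonal to $JQ$ and $\nabla Q$,
\[
M_j=M(Q_{\mu_j})+O(|\zeta_j-\zeta_j^0|^2),\qquad P_j=\tfrac12M_jv_j+O(|\zeta_j-\zeta_j^0|^2).
\]
Put $p_j=\sup_t(|\mu_j-\mu_j^0|+|v_j-v_j^0|)$. By (A2), $p_j\lesssim\sup_t(|M_j-M(Q)|+|P_j|+|z_j|^2)$. Proposition \ref{pr:dec} and \eqref{eq:MP} yield
\begin{equation}\label{eq:p}
\sum_jp_j^2\lesssim\ep^2+\delta^2A^2 .
\end{equation}

We turn to $S$. Since $S'(Q)=0$ and $S''(Q)=H$,
\begin{equation}\label{eq:coer}
\tfrac14|z_j|^2-Cp_j^2\le S_j-S(Q)\le|z_j|^2+Cp_j^2 .
\end{equation}
By Lemma \ref{lm:profile}, $\D R_j\,\xi_S=\partial_zR^0(z_j)\cL z_j+O(\delta Z_j)$. Thus \eqref{eq:balance} becomes
\[
\dot S_j=q(z_j)+O\big(Z_j\|\eta_j-\Theta(z_j)\|_-+\delta Z_j\|\eta_j\|_-+\delta|\fe_j|\big).
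\]
The polynomial $q$ is a combination of products of two monomials with multidegrees in $\cR$. By minimality, $m\cdot\lambda<2\mu_j^0$ for $m\in\cR$. So (A4) allows us to define the real polynomial $\tilde q=\sum_{k\ne0}q_k/(i\,k\cdot\lambda)$, which is $O(|z|^4)$. By \eqref{eq:poly},
\[
\frac d{dt}\tilde q(z_j)=q(z_j)-q_0(z_j)+O(\delta Z_j^2+\delta Z_j|\rho_j|).
\]
Hence $S_j-\tilde q(z_j)$ has derivative $q_0(z_j)$, up to the errors just listed. Integrate over $[0,t]$, use Lemma \ref{lm:fgr} and \eqref{eq:coer}, and take the supremum over $t$. We obtain
\begin{multline*}
\sup_t|z_j|^2+\int Z_j^2\,dt\lesssim|z_j(0)|^2+p_j^2\\
+\int\Big(Z_j\|\eta_j-\Theta(z_j)\|_-+\delta Z_j\big(\|\eta_j\|_-+|\rho_j|\big)+\delta|\fe_j|\Big)dt .
\end{multline*}
Sum over $j$, and apply \eqref{eq:p} and Propositions \ref{pr:dec}--\ref{pr:rad}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

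Under \eqref{eq:boot}, Propositions \ref{pr:mod}--\ref{pr:damp} give $A^2\lesssim\ep^2+\ep A+o(1)A^2$. Fix $\delta$ so small that this implies $A\le C_0\ep$. Enlarging $C_0\ge1$, we have the same bound at $t_*=0$ by Proposition \ref{pr:dec}. Take $\ep_0\le\delta/(2C_0)$.

The map $t\mapsto\psi(t)\in H^{-2}$ is locally absolutely continuous, and the conditions \eqref{eq:dec} are smooth in $\psi\in H^{-2}$ and in the parameters. While \eqref{eq:boot} holds, their Jacobian in the parameters is invertible, by Lemma \ref{lm:sep} and the argument of Proposition \ref{pr:dec}. So the implicit function theorem continues the decomposition beyond $t_*$, with absolutely continuous parameters. By \eqref{eq:path}, the parameters have limits at the end of any bounded interval on which \eqref{eq:boot} holds. Since $A$ is continuous in $t_*$, the decomposition exists on $[0,\infty)$, with $A\le C_0\ep$.

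The remainder in the theorem is
\[
r=\eta-Uw+\sum_jT_j(\Psi_j-Q_{\mu_j}),
\]
so \eqref{eq:orb} follows from \eqref{eq:bessel}.

By \eqref{eq:zdot} and \eqref{eq:rho}, $z_j$ is uniformly continuous. Since $Z_j\in L^2(0,\infty)$, we get $Z_j\to0$. The set $\cR$ contains a multiple of each $e_l$, so $z_j\to0$. By \eqref{eq:MP}, $M_j$ and $P_j$ converge. Since $\Psi(\mu,0)=Q_\mu$ and $M(Q_\mu)$ is strictly increasing, $\mu_j$ and $v_j$ converge too. Also $\dot a_j=v_j+O(|z_j|+|\rho_j|)$, whence $a_j(t)/t\to v_j^+$.

Finally, the sources $F$ and $\widetilde F$ in the proof of Proposition \ref{pr:rad} have finite norms on $[0,\infty)$. Lemma \ref{lm:lin}(c), applied to their restrictions to $[t,\infty)$, shows that $U(-t)\eta(t)$ converges in $L^2$ to some $w_+$. We have $\|w_+-w\|_2\le A\le C_0\ep$, and \eqref{eq:res} follows. \qed

\section{Large solutions and infinite trains}\label{sec:com}

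\begin{proof}[Proof of Corollary \ref{cor:open}]
Take $\cA=\{\mu_j^+\}$ and $\nu\in(0,1]$ with $2\nu\le|v_j^+-v_k^+|$ for $j\ne k$. Use a large time $t_0$ as the initial time. For $t\ge0$,
\[
|a_j(t_0)-a_k(t_0)+t(v_j^+-v_k^+)|\ge2\nu(t_0+t)-o(t_0),
\]
so $\cJ\to0$ as $t_0\to\infty$. By the Strichartz estimates \cite{KT}, the norm of $Uw_+$ in $L^2_tL^6_x\cap L^{10/3}_{t,x}(t\ge t_0)$ also tends to zero.

The flow is continuous in $L^2$. If we take $t_0$ large, and then the data close to $\psi(0)$, the new solution at time $t_0$ has the form \eqref{eq:data} with $\|w-U(t_0)w_+\|_2$ as small as we wish. Then $\ep$ is as small as we wish, and Theorem \ref{th:main} gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:train}]
Let $T_j^0(t)Q_{\mu_j^0}$ be the exact solitons, and for $N\le\infty$ let $\psi^N_{\rm sol}$ be the sum of the first $N$. Their centers stay at mutual distances at least $d_{jk}$, so these sums are uniformly bounded. The difference $u^N=\psi^N-\psi^N_{\rm sol}$, where $\psi^N$ is the solution built on $N$ solitons, must solve
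\[
(\partial_t-J\Delta)u^N=J\big(f(\psi^N_{\rm sol}+u^N)-f(\psi^N_{\rm sol})\big)+J\cE^N,\qquad u^N(0)=w .
\]
Here $|\cE^N|\lesssim I$, where $I\in L^1_tL^2_x$ is formed with all the unperturbed trajectories. As a function of $u$, the nonlinearity has derivative $O(1+|u|^{p-1})$. The subcritical contraction argument \cite[Chapter 4]{Ca} therefore gives a unique local solution, on a time interval depending only on its $L^2$ norm, uniformly in $N\le\infty$. With dominated convergence it also gives $u^N\to u^\infty$ in $L^2$, uniformly on compact subintervals of the lifespan of $u^\infty$.

For finite $N$, Section \ref{sec:proof} gives $A\lesssim\ep'$. Integrating \eqref{eq:tbc} in the frame $v_j^0=0$, we find
\[
T_j(t)Q_{\mu_j(t)}-T_j^0(t)Q_{\mu_j^0}=T_j^0(t)\phi_j(t),\qquad \sum_j\|\phi_j(t)\|_*^2\le C(t),
\]
where $C(t)$ is locally bounded and independent of $N$. By \eqref{eq:bessel} and \eqref{eq:orb}, $u^N$ is bounded in $L^2$ on bounded time intervals. Hence $u^\infty$ is global.

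Fix $t$, and choose a subsequence along which the parameters of each soliton at time $t$ converge. The sums $\sum_{j\le N}T_j^0(t)\phi_j(t)$ then converge weakly in $L^2$ to the corresponding sum with the limiting parameters. The bound \eqref{eq:orb} passes to the limit by lower semicontinuity. Since $\|U(t)w\|_2\le\ep'$, the corollary follows.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lm:profile}]
The construction adapts that of \cite{CM} to our setting. We first find $\Psi$ and $\hat\xi$, polynomial in $z$ and smooth in $\mu$, such that the Taylor series in $z$ of
\[
\hat R=X(\Psi)-\D\Psi\,\hat\xi
\]
contains no multidegree $m$ with $m\cdot\lambda<\mu^0$. There are only finitely many such $m$, and we use induction on $|m|$.

Let $\cL_\mu=J(\Delta-\mu+f'(Q_\mu))$, and let $\Pi_l^\pm(\mu)$ be its Riesz projection for a small disc around $\pm i\lambda_l$. Put $\Psi_1(\mu)z=\sum_{l,\pm}\Pi_l^\pm(\mu)z_l^\pm$. Then $\cL_\mu\Psi_1(\mu)=\Psi_1(\mu)\Lambda_\mu$, where $\Lambda_\mu$ is a real operator on $\cZ$ which preserves each $\ker(\cL\mp i\lambda_l)$ and equals $\cL$ at $\mu^0$. The choice
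\[
\Psi=Q_\mu+\Psi_1(\mu)z,\qquad \hat\xi=\big(\mu,0,0,(0,\Lambda_\mu z)\big)
\]
removes the terms with $|m|\le1$.

Let $|m|\ge2$ and $m\cdot\lambda<\mu^0$. Add polynomials $V$ and $\xi^\sharp$, of multidegree $m$ and weight $k$, to $\Psi$ and $\hat\xi$. Up to terms of higher degree, $\hat R$ changes by
\begin{equation}\label{eq:hom}
\cL_\mu V-\partial_zV\,\Lambda_\mu z-\D\Psi(\mu,0)\,\xi^\sharp,
\end{equation}
which has the same multidegree and weight. At $\mu^0$ this is $(\cL-ik\cdot\lambda)V-\D\Psi(\zeta^0)\xi^\sharp$, and $|k\cdot\lambda|<\mu^0$. There are three cases.
\begin{itemize}
\item If $k\notin\{0,\pm e_l\}$, then $ik\cdot\lambda$ is in the resolvent set of $\cL$ by (A4). We take $\xi^\sharp=0$.
\item If $k=0$, we let $\xi^\sharp$ have no $z$-component, so that $\D\Psi(\zeta^0)\xi^\sharp$ ranges over the generalized kernel. We let $V$ take values in the complementary spectral subspace of $\cL$.
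\item If $k=\pm e_l$, we let $\xi^\sharp$ take values in $\ker(\cL\mp i\lambda_l)$, and $V$ in the complementary spectral subspace.
\end{itemize}
In each case \eqref{eq:hom} is an isomorphism from these pairs, with $V$ valued in $H^2$, onto the $L^2$-valued polynomials of the given multidegree and weight. This holds at $\mu^0$, hence nearby. So we can cancel the corresponding term of $\hat R$, smoothly in $\mu$. The solutions for $k$ and $-k$ are complex conjugate, so $\Psi$ and $\hat\xi$ remain real.

The operator $V\mapsto\partial_zV\Lambda_\mu z$ has spectrum near $ik\cdot\lambda$, away from $\pm i[\mu,\infty)$. Hence $V\mapsto J(\Delta-\mu)V-\partial_zV\Lambda_\mu z$ is inverted by a smooth matrix Fourier multiplier of order $-2$. Since $f'(Q_\mu)\in\cS$, iteration in weighted Sobolev spaces shows that $V$ is smooth in $\mu$ with values in $\cS$. The same applies to $\Psi_1$. This completes the induction.

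By (A4), each monomial left in $\hat R$ has $m\cdot\lambda>\mu^0$, and so is divisible by a monomial with multidegree in $\cR$. This is true in particular of all monomials of high degree. Taylor's formula therefore gives $\hat R=\sum_\alpha z^\alpha\hat r_\alpha(\zeta)$ with smooth $\hat r_\alpha$.

Let $\Pi_\zeta$ be the skew-orthogonal projection onto $\Ran\D\Psi(\zeta)$. It is smooth in $\zeta$ and equals $P_d$ at $\zeta^0$. Define
\[
R=(1-\Pi_\zeta)\hat R,\qquad \xi_*=\hat\xi+(\D\Psi)^{-1}\Pi_\zeta\hat R=\hat\xi+O(Z).
\]
Then \eqref{eq:profile} holds. The nonlinear terms in the $z_l$-component of $\hat\xi$ have weight $\pm e_l$, so they are $O(|z||z_l|)$. This proves (ii).

To finish the proof of (i), put $\mu=\mu^0$ and retain only the monomials that contain no $z_l^-$. The only such terms in $\hat\xi$ are the constant and linear ones. If $V_m$ denotes the term of $\Psi$ with multidegree and weight $m$, equation \eqref{eq:hom} gives inductively $(\cL-i\,m\cdot\lambda)V_m+G_m=0$, that is $V_m=\Phi_m$, for $m\cdot\lambda<\mu^0$. For $m\in\cR$ we have $V_m=0$, so the corresponding term of $\hat R$ is $G_m$. By minimality, no other multidegree in $\cR$ can have weight $m$. The part of $R^0$ of weight $m$ is thus $P_cG_m$.
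\end{proof}

\begin{thebibliography}{CKSTT2}

\bibitem[AFS]{AFS} W. K. Abou Salem, J. Fr\"ohlich and I. M. Sigal, Colliding solitons for the nonlinear Schr\"odinger equation, Comm. Math. Phys. 291 (2009).

\bibitem[Ba]{Ba} D. Bambusi, Asymptotic stability of ground states in some Hamiltonian PDEs with symmetry, Comm. Math. Phys. 320 (2013); arXiv:1107.5835.

\bibitem[Be1]{Be} M. Beceanu, New estimates for a time-dependent Schr\"odinger equation, Duke Math. J. 159 (2011); arXiv:0909.4029.

\bibitem[Be2]{Be2} M. Beceanu, A critical center-stable manifold for Schr\"odinger's equation in three dimensions, Comm. Pure Appl. Math. 65 (2012).

\bibitem[BK]{BK} M. Ben-Artzi and S. Klainerman, Decay and regularity for the Schr\"odinger equation, J. Anal. Math. 58 (1992).

\bibitem[BP]{BP} V. S. Buslaev and G. S. Perelman, On the stability of solitary waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).

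\bibitem[Ca]{Ca} T. Cazenave, {\it Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, 2003.

\bibitem[CL]{CL} T. Cazenave and P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982).

\bibitem[CK]{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).

\bibitem[CKSTT1]{CKSTT1} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Polynomial upper bounds for the orbital instability of the 1D cubic NLS below the energy norm, Discrete Contin. Dyn. Syst. 9 (2003).

\bibitem[CKSTT2]{CKSTT2} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Polynomial upper bounds for the instability of the nonlinear Schr\"odinger equation below the energy norm, Commun. Pure Appl. Anal. 2 (2003); arXiv:math/0212113.

\bibitem[CP]{CP} A. Contreras and D. Pelinovsky, Stability of multi-solitons in the cubic NLS equation, J. Hyperbolic Differ. Equ. 11 (2014); arXiv:1307.2975.

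\bibitem[Cu]{Cu} S. Cuccagna, On asymptotic stability of moving ground states of the nonlinear Schr\"odinger equation, Trans. Amer. Math. Soc. 366 (2014); arXiv:1107.4954.

\bibitem[CM]{CM} S. Cuccagna and M. Maeda, Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method, J. Evol. Equ. 22 (2022); arXiv:2111.02681.

\bibitem[DSY]{DSY} Q. Deng, A. Soffer and X. Yao, Endpoint Strichartz estimates for charge transfer Hamiltonians, arXiv:1507.03870.

\bibitem[ES]{ES} M. B. Erdo\u gan and W. Schlag, Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II, J. Anal. Math. 99 (2006); arXiv:math/0504585.

\bibitem[KT]{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).

\bibitem[KoT]{KoT} H. Koch and D. Tataru, Multisolitons for the cubic NLS in 1-d and their stability, Publ. Math. IH\'ES 139 (2024).

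\bibitem[MMT]{MMT} Y. Martel, F. Merle and T.-P. Tsai, Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations, Duke Math. J. 133 (2006).

\bibitem[MP]{MP} T. Mizumachi and D. Pelinovsky, B\"acklund transformation and $L^2$-stability of NLS solitons, Int. Math. Res. Not. (2012); arXiv:1011.5922.

\bibitem[P]{P} G. Perelman, Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations, Comm. Partial Differential Equations 29 (2004).

\bibitem[RSS]{RSS} I. Rodnianski, W. Schlag and A. Soffer, Asymptotic stability of $N$-soliton states of NLS, arXiv:math/0309114.

\bibitem[Si]{Si} I. M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Comm. Math. Phys. 153 (1993).

\bibitem[SW]{SW} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999).

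\bibitem[W1]{W1} M. I. Weinstein, Modulational stability of ground states of nonlinear Schr\"odinger equations, SIAM J. Math. Anal. 16 (1985).

\bibitem[W2]{W2} M. I. Weinstein, Lyapunov stability of ground states of nonlinear dispersive evolution equations, Comm. Pure Appl. Math. 39 (1986).

\end{thebibliography}

\end{document}
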